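\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Square-free values in short intervals]
{On square-free and power-free values of polynomials in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the square-free values of an irreducible
quadratic polynomial have the expected density in every interval $(X,X+H]$
with $H\ge X^{1/3+\epsilon}$, and those of an irreducible cubic when
$H\ge X^{0.605}$. More generally, for an irreducible polynomial of degree
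$d\ge3$ and any $k>9d/16$, we count the $k$-free values in all intervals of
length $X^\theta$ with $\theta>1-\sqrt{1-9d/(16k)}$. In particular, intervals
shorter than $\sqrt X$ suffice whenever $k>3d/4$.
\end{abstract}

\maketitle

\section{Introduction -- the classical problems}

This paper concerns a question of Carmon \cite{Carmon}: how short can an
interval be, if the square-free values of a given polynomial are always to
have their expected density in it? We begin with the history of the problem.
Our results are stated in section \ref{new}.

\subsection{Power-free values of polynomials}
Let $k\ge2$. An integer is \emph{$k$-free} if no $k$-th power of a prime
divides it. For $f\in\Z[x]$ put
\[
\rho(b)=\#\{a \bmod b: f(a)\equiv0 \bmod b\},\qquad
c_{f,k}=\prod_p\Big(1-\frac{\rho(p^k)}{p^k}\Big).
\]
If $f$ has no repeated roots, the integers $n$ with $f(n)$ $k$-free are
conjectured to have density $c_{f,k}$. For irreducible $f$ of degree $d$, this
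was proved for $k\ge d$ by Ricci \cite{Ricci}, for $k=d-1$ by Hooley
\cite{Hooley}, and for $k\ge(3d+1)/4$ by Browning \cite{Browning}, following
work of Heath-Brown and Salberger. For binomials $x^d+c$, Heath-Brown
\cite{HB13} reached $k\ge(5d+3)/9$. The case $k=d-2$, which includes
square-free values of quartics, is treated in a recent preprint of OpenAI
\cite{OpenAI}. Granville \cite{Granville} deduced the square-free case in all
degrees from the $ABC$ conjecture.

\subsection{Short intervals}
Write
\[
N_{f,k}(X,H)=\#\{X<n\le X+H: f(n)\text{ is $k$-free}\}.
\]
The case $k=2$ of the following is Question 3 of \cite{Carmon}.

\begin{question}\label{q}
How small may $H=H(X)$ be, if $N_{f,k}(X,H)\sim c_{f,k}H$ is to hold as
$X\to\infty$, with no exceptional $X$?
\end{question}

One expects that $H=X^\epsilon$ is admissible. For $f(x)=x$ and $k=2$, the
exponent $1/5$ of Filaseta--Trifonov \cite{FT} and Tolev \cite{Tolev} was
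slightly lowered by Pandey \cite{Pandey}. In higher degree, the published
results known to us are much weaker.
\begin{itemize}
\item For square-free values of $n^2+1$, the error terms of Estermann
\cite{Estermann} and Heath-Brown \cite{HB12} allow $H=X^{2/3+\epsilon}$ and
$H=X^{7/12+\epsilon}$ respectively.
\item For square-free values of cubics, and more generally for $k=d-1$, the
error term of Reuss \cite{Reuss} allows $H=X^{1-\delta}$ with a small
$\delta>0$.
\item For $k\ge d+1$, there is a line of work devoted to short intervals, by
Nair \cite{Nair}, Huxley--Nair \cite{HN} and Filaseta \cite{Filaseta}; see also
\cite{FT96}. Filaseta's exponent is $d/(2k-d+r)$, where $r$ is the largest
integer with $r(r-1)<2d$. For $d\ge 2$ it is never below $d/(2k)$.
\end{itemize}

\section{From function fields to the integers}

\subsection{Square-free values over function fields}
Over $\mathbb F_q[t]$, Poonen \cite{Poonen} proved the square-free density
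conjecture in all degrees. Carmon \cite{Carmon} showed that it persists in
intervals of polylogarithmic size. Both proofs control large square factors by
differentiating with respect to $t$, an operation with no counterpart in
$\Z$. We keep the division into small, medium and large divisors used in
\cite{Carmon}, but treat the large primes by a determinant method.

\subsection{New results}\label{new}

\begin{thm}\label{main}
Let $f\in\Z[x]$ be irreducible over $\Q$ of degree $d\ge3$, let $k>9d/16$, and
let
\[
\theta>1-\sqrt{1-\frac{9d}{16k}}.
\]
Then there is $\delta>0$ such that, uniformly for $X^\theta\le H\le X$,
\begin{equation}\label{asymp}
N_{f,k}(X,H)=c_{f,k}H+O(HX^{-\delta}).
\end{equation}
\end{thm}

The exponent is below $1/2$ as soon as $k>3d/4$. Thus Browning's asymptotic
holds, throughout its range, in intervals shorter than $\sqrt X$. For
$k\ge d+1$ the exponent is below $0.34\,d/k$, so it improves on that of
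\cite{Filaseta} in every case. For quadratics the method gives slightly more
than the formula above would suggest.

\begin{thm}\label{quad}
Let $f\in\Z[x]$ be a quadratic which is irreducible over $\Q$, let $k\ge2$,
and let $\theta>1/(2k-1)$. Then \eqref{asymp} holds for some $\delta>0$,
uniformly for $X^\theta\le H\le X$.
\end{thm}

For Carmon's question we obtain the following.

\begin{cor}\label{cor}
Let $f\in\Z[x]$ be non-constant, without repeated roots. Then
$N_{f,2}(X,H)=(c_{f,2}+o(1))H$ for $X^\theta\le H\le X$ in each of these cases:
\begin{enumerate}
\item all irreducible factors of $f$ have degree at most $2$, and
$\theta>1/3$;
\item all irreducible factors of $f$ have degree at most $3$, and
$\theta>1-\sqrt{10}/8=0.6047\ldots$.
\end{enumerate}
\end{cor}

These results fall short of the conjectured range $H=X^\epsilon$, and they do
not cover square-free values in degree four or more. In the Appendix we add a
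conditional result on Question 2 of \cite{Carmon}, about sums of a $k$-th power
and a square-free integer.

The proof rests on two ideas. First, if $p^k\mid f(n)$, we attach to $n$ a
fraction $\tau$ of height at most $\sqrt p$ which is congruent to $n^{\pm1}$
modulo $p$. There is then a large space of polynomials $F$ for which
$F(n,\tau)$ is divisible by a power of $p$ that pays for its whole denominator.
We therefore work with the points $(n,\tau)$ of a plane, whatever the degree of
$f$, and the size of $p$ drops out of the main estimate.

Second, we cover these points by auxiliary curves, using each curve on the
\emph{longest} interval of values of $\tau$ on which its equation is small.
On that interval the equation is only just small. Filtering our space by its
powers then shows that, apart from some explicit rational curves, the number of
points on the curve is at most proportional to the length of the interval.

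Several ingredients are borrowed. The real determinant method is due to
Bombieri and Pila \cite{BP}. Its $p$-adic and approximate forms are due to
Heath-Brown \cite{HB02,HB09}, and the approximate form was applied to
power-free values in \cite{HB12,HB13,Reuss}. Forcing divisibility by weighted
vanishing is familiar from the methods of Thue--Siegel and Coppersmith. Passing
from a small polynomial to a small irreducible factor is a device of Gelfond.
The removal of polynomials with prescribed critical values
(Lemma \ref{rigid}) follows an idea in \cite{OpenAI}.

\section{Proof of main theorem}\label{proof}

We allow any $d\ge2$ with $k>9d/16$ until the last step, since most of the
argument also serves for Theorem \ref{quad}. Note that $d/k<2$.

By decreasing $\theta$ and cutting the interval into pieces, we may assume that
$\theta<1$, that $H\asymp X^\theta$, and that $X$ is a large integer. Put
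\begin{equation}\label{tstar}
w=2-\theta,\qquad t_*=\frac{9d}{16kw}.
\end{equation}
The hypothesis of Theorem \ref{main} says that $t_*<\theta$.

Let $Y=H^{1/4}$. With $n$ restricted to $(X,X+H]$, define
\begin{align*}
N'&=\sum_{b\le Y}\mu(b)\,\#\{n: b^k\mid f(n)\},\\
N''&=\#\{n: b^k\mid f(n)\text{ for some square-free }b\in(Y,Y^3]\},\\
N'''&=\#\{n: p^k\mid f(n)\text{ for some prime }p>Y^2\}.
\end{align*}
The indicator of $f(n)$ being $k$-free is $\sum_{b^k\mid f(n)}\mu(b)$. A
square-free $b>Y$ has either a prime factor exceeding $Y^2$ or a divisor in
$(Y,Y^3]$. Hence the divisor bound gives
\begin{equation}\label{split}
N_{f,k}(X,H)=N'+O\big(X^\epsilon(N''+N''')\big).
\end{equation}

\subsection{Bounding $N'$ and $N''$: Small and medium divisors}
For square-free $b$ we have $\rho(b^k)\ll b^\epsilon$, and
$\#\{n:b^k\mid f(n)\}=\rho(b^k)(H/b^k+O(1))$. Summing over $b$,
\begin{equation}\label{easy}
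|N'-c_{f,k}H|+N''\ll X^\epsilon(H/Y+Y^3)\ll H^{3/4}X^\epsilon.
\end{equation}
Theorem \ref{main} now follows from the next bound, whose proof occupies the
rest of this section.

\begin{prop}\label{large}
If $d\ge3$, then $N'''\ll X^\epsilon(X^{t_*}+H^{1/2})$.
\end{prop}

Below, $\eta>0$ is small and fixed, and $l$ is a large multiple of $d$ which
does not depend on $X$. Implied constants may depend on $f,k,\theta,\eta,l$,
with the following exception. Those occurring in exponents of $X$, and in error
terms for quantities depending only on $l$ and the fixed parameters, are
independent of $l$.

\subsection{Bounding $N'''$: From large primes to points in the plane}
We first set aside a thin set of integers. Let $\alpha_1,\dots,\alpha_d$ be the
roots of $f$. Call $R\in\Q[y]$ \emph{special} if it has degree $d(k-1)+1$ and
each $R-\alpha_i$ has a zero of multiplicity at least $k$. Let $\cE$ be the set
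of integers $R(r)$ with $R$ special and $r\in\Q$.

\begin{lem}\label{rigid}
The interval $(X,X+H]$ contains $O(H^{1/3})$ elements of $\cE$.
\end{lem}
\begin{proof}
Counting the zeros of $R'$ shows that a special $R$ has exactly one critical
point above each $\alpha_i$, and no other finite critical points. The sphere
has only finitely many covers of given degree and branch locus. So there are
finitely many special $R$ up to complex affine substitutions in $y$.

A substitution relating two special polynomials must match up their $d\ge2$
critical points. It is therefore unique, and hence defined over $\Q$. Thus
finitely many $R$ account for all of $\cE$. For each of them, the $r$ with
$R(r)\in\Z$ have bounded denominators, and $\deg R\ge3$. The bound follows.
\end{proof}

For each $n\notin\cE$ counted by $N'''$, choose a prime $p>H^{1/2}$ with
$p^k\mid f(n)$. At the cost of a factor $\log X$ we may assume $P<p\le2P$,
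where $H^{1/2}\le P\ll X^{d/k}$. As $p^k>H$, each prime is chosen by at most $d$
values of $n$.

Let $K=\Q(\alpha)$, where $f(\alpha)=0$. Since $p$ is large, Hensel's lemma
gives an embedding $K\to\Q_p$ under which $\alpha$ is a unit and
$n\equiv\alpha\pmod{p^k}$. By the pigeonhole principle, $n$ is congruent modulo
$p$ to a non-zero fraction whose numerator and denominator are at most
$\sqrt p$ in absolute value. Inverting this fraction if necessary, we find
\[
\tau=u/v\in[-1,1],\qquad \gcd(u,v)=1,\qquad 1\le v\le\sqrt p,\qquad
\tau\equiv\lambda\pmod p,
\]
where $\lambda\in\{\alpha,1/\alpha\}$. Put $m=2$ if
$\tau\equiv\lambda\pmod{p^2}$, and $m=1$ otherwise.

We fix one of the four possibilities for $(\lambda,m)$, and let $\cS$ be the
set of the corresponding points $z=(n,\tau)$. Each point carries its own $p$,
$v$ and embedding. Our task is to bound $\#\cS$.

Let $\varphi\in\Z[y]$ be the minimal polynomial of $\lambda$. Then $p^m$
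divides the non-zero integer $v^d\varphi(\tau)\ll p^{d/2}$. This has two
consequences: each $\tau$ occurs in only $O(1)$ points of $\cS$, and we may
assume $d\ge4$ if $m=2$.

For a non-zero $F\in\Q[x,y]$, write $F=\sum c_{ij}(x-\alpha)^i(y-\lambda)^j$
with $c_{ij}\in K$, and define
\[
\nu(F)=\min\{ki+mj:c_{ij}\ne0\}.
\]
Then $\nu(FG)=\nu(F)+\nu(G)$. If $F\in\Z[x,y]$, the $c_{ij}$ are $p$-adic
integers, and so
\begin{equation}\label{integral}
v^{\deg_yF}\,p^{-\nu(F)}F(z)\in\Z\qquad(z\in\cS).
\end{equation}
Put $\gamma=4km/d$, and consider the vector space
\[
V_l=\{F\in\Q[x,y]:\ \deg_xF\le l,\ \deg_yF\le\gamma l,\ \nu(F)\ge\gamma l/2\}.
\]
There are $\gamma^2l^2/(8km)+O(l)$ pairs $(i,j)$ with $ki+mj<\gamma l/2$, and
each imposes at most $d$ linear conditions over $\Q$. Hence
\begin{equation}\label{dim}
M:=\dim V_l\ \ge\ \gamma l^2-\frac{d\gamma^2l^2}{8km}-O(l)
=\frac{\gamma l^2}2-O(l).
\end{equation}

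\subsection{A bound for determinants}
For an interval $I\subseteq[-1,1]$, let $\cS_I$ be the set of points of $\cS$
with $\tau\in I$, and put
\[
|F|_I=\sup\{|F(x,y)|:X\le x\le X+H,\ y\in I\}.
\]
Rescaling to the unit square and using compactness, we see that polynomials of
bounded degree satisfy
\begin{equation}\label{norms}
|F|_I\,|G|_I\ll|FG|_I,\qquad\text{and}\qquad
|F|_{I'}\ll|F|_I\quad\text{if }I\subset I',\ |I'|=2|I|.
\end{equation}
Let $T=t_*/m=9/(4\gamma w)$, and define
\[
E(t)=\begin{cases}(1-w/4)(1-t/T),&0\le t\le T,\\[2pt]
1-\sqrt{t/T},&T\le t\le T+2\eta.\end{cases}
\]

\begin{lem}\label{det}
Let $|I|=X^{-t}$ with $0\le t\le T+2\eta$. Let $F_1,\dots,F_M$ be a $\Z$-basis
of $V_l\cap\Z[x,y]$. Let $L_1,\dots,L_M$ be linear functionals on
$V_l\otimes\R$ satisfying $|L_r(F)|\ll|F|_I$. Then
\[
\det\big(L_r(F_s)\big)\ll X^{M(lE(t)+O(1))}.
\]
\end{lem}
\begin{proof}
Up to sign the determinant does not depend on the basis, so we may take one
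which is independent of $X$. By Hahn--Banach, the $L_r$ extend with the same
bound to all real polynomials of bidegree at most $(l,\gamma l)$.

Fix $\tau_0\in I$, and expand $x^{-l}F_s$ in powers of $1/x-1/X$ and
$y-\tau_0$. This writes $F_s$ as a combination, with bounded coefficients, of
the polynomials
\[
e_{ij}=x^{l-i}(1-x/X)^i(y-\tau_0)^j\qquad(0\le i\le l,\ 0\le j\le\gamma l).
\]
They satisfy $|e_{ij}|_I\ll X^{l-wi-tj}$. By multilinearity, it suffices to
show that the average of $wi+tj$ over any $M$ distinct such pairs $(i,j)$ is at
least $l(1-E(t))-O(1)$.

Replace each pair by the unit square having it as lower left corner. Among
regions of area $M$ in the positive quadrant, the average of $wi+tj$ is least
on a triangle $\{wi+tj\le\text{const}\}$. Using \eqref{dim}, we find for
$t\ge T$ that the average is at least
\[
\tfrac23\sqrt{2wtM}-O(1)\ \ge\ l\sqrt{t/T}-O(1),
\]
as required. Next, since $j\le\gamma l$, the average of $i$ is at least
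$M/(2\gamma l+2)-O(1)\ge l/4-O(1)$. For $t\le T$ we combine the two estimates
through the identity
\[
wi+tj=\frac tT\,(wi+Tj)+\Big(1-\frac tT\Big)wi.\qedhere
\]
\end{proof}

\subsection{Covering the points by curves}\label{cover}
For a non-zero $G\in\Z[x,y]$, put
\[
\|G\|_I=(2P)^{(\deg_yG)/2}\,P^{-\nu(G)}\,|G|_I.
\]
By \eqref{integral}, if $\|G\|_I<1$ then $G$ vanishes on $\cS_I$.

\begin{lem}\label{small}
There is a constant $D$, independent of $X$, with the following property. If
$|I|=X^{-t}$ with $T+\eta\le t\le T+2\eta$, then $\|G\|_I<1$ for some primitive
irreducible $G\in\Z[x,y]$ of positive degree at most $D$.
\end{lem}
\begin{proof}
Here $E(t)\le E(T+\eta)<0$. Choose $l$ so large that the bound in
Lemma \ref{det} is $O(X^{-M})$. Take $z_1,\dots,z_M\in[X,X+H]\times I$
maximizing $|\det F_s(z_r)|$. Cramer's rule gives
$|F|_I\le M\max_r|F(z_r)|$ for $F\in V_l$. Minkowski's theorem on linear forms
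therefore gives a non-zero $F\in V_l\cap\Z[x,y]$ with $|F|_I\ll X^{-1}$.

By the definition of $V_l$, also $\|F\|_I\ll X^{-1}$. Both $\deg_y$ and $\nu$
are additive, so by \eqref{norms} the product of $\|G\|_I$ over the primitive
irreducible factors of $F$, with multiplicity, is $O(X^{-1})$. Hence one factor
has $\|G\|_I<1$.
\end{proof}

Consider the intervals obtained from $[-1,0]$ and $[0,1]$ by repeated
bisection, including these two. Call such an $I$ \emph{marked} if $\|G\|_I<1$
for some primitive irreducible $G$ of positive degree at most $D$. By
Lemma \ref{small}, the maximal marked intervals cover $[-1,1]$. They have
disjoint interiors and length $\gg X^{-T-\eta}$. As $T\le t_*$, summing over
them gives
\begin{equation}\label{sum}
\sum_I\max\big(1,|I|X^{t_*}\big)\ll X^{t_*+\eta}.
\end{equation}
Proposition \ref{large} will thus follow once we prove, for every maximal
marked $I$, that
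\begin{equation}\label{goal}
\#\cS_I\ll\begin{cases}X^{2\eta}H^{1/2},&|I|=1,\\[2pt]
X^{2\eta}\max\big(1,|I|X^{t_*}\big),&|I|<1.\end{cases}
\end{equation}

Fix such an $I$, of length $X^{-t}$, and a polynomial $G$ marking it. Write
\[
a=\deg_xG,\qquad b=\deg_yG.
\]
Since $\|G\|_I<1$, the coefficients of $G$ are $\ll X^{O(1)}$. If $a=0$ or
$b=0$, then $\#\cS_I\ll1$. We therefore assume $a,b\ge1$.

\subsection{Counting the points on a curve}
We need the following form of Heath-Brown's $p$-adic argument \cite{HB02}.

\begin{lem}\label{padic}
Suppose we are given boundedly many families
$F_{s,1},\dots,F_{s,M_s}\in\Z[x,y]$, of bounded size and degree, each linearly
independent over $\Q$ modulo $G$. For $z\in\cS_I$, let $c_s(z)$ be a product of
integer powers of $v$ and $p$ such that all $c_s(z)F_{s,i}(z)$ are integers.
Suppose that $\sigma\ge0$ and that
\[
\prod_s\det\big(c_s(z_{s,j})F_{s,i}(z_{s,j})\big)_{i,j\le M_s}\ll X^\sigma
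\]
for all choices of $z_{s,j}\in\cS_I$. If $B=\sum_s\binom{M_s}2$ is positive,
then $\#\cS_I\ll X^{\eta+\sigma/B}$.
\end{lem}
\begin{proof}
Put $Q=X^{\eta+\sigma/B}$, and discard the $O(1)$ singular points of $G=0$. At
each remaining point $z$, some first partial derivative of $G$ is a non-zero
rational number of height $\ll X^{O(1)}$. So one of the first $O(1)$ primes
$q>Q$ divides neither its numerator nor $vp$. Partition the points according
to this prime and to $z\bmod q$. As $G$ is primitive, there are $O(Q)$ classes.

Within one class, Hensel's lemma expresses both coordinates as power series
over $\Z_q$ in a parameter lying in $q\Z_q$. The $s$-th determinant, formed
from points of that class, is therefore divisible by
$q^{0+1+\dots+(M_s-1)}$.

By B\'ezout's theorem, a non-trivial rational combination of the $s$-th family
vanishes at only $O(1)$ points of $G=0$. If a class had more than a certain
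bounded number of points, we could thus choose the $z_{s,j}$ in it with every
determinant non-zero. The product would then have absolute value at least
$q^B>X^{\sigma+\eta}$, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{goal} when $|I|=1$]
Suppose first that $b\ge2$. Apply Lemma \ref{padic} to the single family
$(x-X)^iy^j$ with $0\le i<l$ and $j\in\{0,1\}$, taking $c(z)=v$. The
determinant is $\ll H^{l^2}X^{O(l)}$, and $B=2l^2-l$. For large $l$ this gives
\eqref{goal}.

Now suppose $b=1$, and write $G=g_1(x)y-g_0(x)$ with $g_0,g_1$ coprime. We show
that $\cS_I$ is empty. Since $G$ has integer coefficients, $|G|_I\gg1$. So
$\|G\|_I<1$ forces $\nu(G)>0$, that is, $G(\alpha,\lambda)=0$. Coprimality then
gives $g_1(\alpha)\ne0$, whence $\nu(G)\le m$.

Let $h(x)$ be $G(x,x)$ if $\lambda=\alpha$, and $xG(x,1/x)$ if
$\lambda=1/\alpha$. Then $f$ divides $h$. If $h\ne0$, then $|h|\gg X^d$ at one
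of the first few integers after $X$. Hence $|G|_I\gg X^{d-1}$, and
\[
\|G\|_I\gg X^{d-1}P^{1/2-m}.
\]
The right side tends to infinity, because $P\ll X^{d/k}$ with $d/k<2$, and
$d\ge2m$. This is impossible, so $h=0$. Every point of $\cS_I$ then has
$\tau=n^{\pm1}$, whereas the height of $\tau$ is at most $\sqrt{2P}<X$.
\end{proof}

From now on $|I|<1$. The parent of $I$ is not marked, so \eqref{norms} gives
\begin{equation}\label{critical}
\|G\|_I\gg1.
\end{equation}
This is where the maximality of $I$ is used. Let $V^{(s)}$ be the subspace of
$V_l$ consisting of the multiples of $G^s$, and put
$M_s=\dim V^{(s)}/V^{(s+1)}$. Then $\sum_sM_s=M$. Moreover $M_s=0$ for
$s>\kappa l$, where
\[
\kappa=\min(1/a,\ \gamma/b)\le1.
\]
By Cauchy--Schwarz,
\begin{equation}\label{CS}
\sum_sM_s^2\ge\frac{M^2}{\kappa l+1}.
\end{equation}

\begin{prop}\label{curve}
We have $\#\cS_I\ll X^{\eta+\beta+O(1/l)}$, where
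\[
\beta=\frac{2lM\max(E(t),0)}{\sum_sM_s^2}.
\]
\end{prop}
\begin{proof}
Choose a $\Z$-basis of $V_l\cap\Z[x,y]$ adapted to the filtration $V^{(s)}$. By
Gauss's lemma it has the form $G^sF_{s,i}$, $1\le i\le M_s$, with
$F_{s,i}\in\Z[x,y]$. For each $s$, the $F_{s,i}$ are linearly independent
modulo $G$. When $M_s>0$, put
\[
c_s(z)=v^{\gamma l-sb}\,p^{\,s\nu(G)-\gamma l/2}.
\]
We have $\deg_yF_{s,i}\le\gamma l-sb$ and $\nu(F_{s,i})\ge\gamma l/2-s\nu(G)$.
So $c_s(z)F_{s,i}(z)\in\Z$ by \eqref{integral}. Also, by \eqref{critical},
\[
c_s(z)\ll P^{\,s(\nu(G)-b/2)}\ll|G|_I^{\,s}.
\]

Given points $z_{s,j}\in\cS_I$, define functionals on $V^{(s)}\otimes\R$ by
\[
L_{s,j}(G^sF)=c_s(z_{s,j})F(z_{s,j}).
\]
By \eqref{norms}, $|L_{s,j}(G^sF)|\ll|G|_I^{\,s}|F|_I\ll|G^sF|_I$. Extend them
to $V_l\otimes\R$ with the same bound.

Since $G$ vanishes on $\cS_I$, the functional $L_{s,j}$ vanishes on
$V^{(s+1)}$. The matrix of these $M$ functionals on our basis is therefore
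block triangular, and its determinant is the product appearing in
Lemma \ref{padic}. By Lemma \ref{det}, we may take
$\sigma=M\big(l\max(E(t),0)+O(1)\big)$. Finally, $2B=\sum_sM_s^2-M$, and
$M/\sum_sM_s^2=O(1/l)$ by \eqref{dim} and \eqref{CS}.
\end{proof}

\subsection{Curves of degree one in $x$}
Proposition \ref{curve} is weakest when $a=1$ and $b$ is small. We show that
such curves carry very few points.

\begin{lem}\label{graph}
Suppose $a=1$ and $m=1$. Then either $\#\cS_I\ll X^\eta$, or
\[
b\ge d(k-1)+2\qquad\text{and}\qquad\nu(G)\le k.
\]
\end{lem}
\begin{proof}
Write $G=r_1(y)x-r_0(y)$ with $r_0,r_1$ coprime. On $\cS_I$ we have
$n=R(\tau)$, where $R=r_0/r_1$ is a rational function of degree $b$. Let
$\tilde r_0,\tilde r_1$ be the corresponding binary forms of degree $b$. As $n$
is an integer and $\gcd(u,v)=1$, the number $\tilde r_1(u,v)$ divides their
resultant. That resultant is a non-zero integer of size $X^{O(1)}$, so
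$\tilde r_1(u,v)$ takes $O(X^\epsilon)$ values $h$, all non-zero.

Suppose $R$ has at least two distinct poles in $\mathbb P^1(\C)$. Then each
equation $\tilde r_1(u,v)=h$ has $O(X^\epsilon)$ coprime solutions with
$|u|,|v|\le X$. Indeed, there are three cases.
\begin{itemize}
\item If $\tilde r_1$ has two coprime non-constant factors over $\Q$, their
values divide $h$, and determine $(u,v)$ in $O(1)$ ways.
\item If $\tilde r_1$ is a multiple of a power of an irreducible quadratic
form, we use the classical bound for representations by such a form.
\item Otherwise we reach a Thue equation of some degree $r\ge3$. It has
$O(r^{1+\omega(h)})$ coprime solutions, with an absolute constant, by
Bombieri--Schmidt \cite{BS}.
\end{itemize}
Thus $\#\cS_I\ll X^\eta$.

Suppose instead that $R$ has a single pole, which is then rational. Write
\[
r_0-\alpha r_1=(y-\lambda)^eg(y),\qquad g\in K[y],\quad g(\lambda)\ne0.
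\]
The norm of $g(\lambda)$ has height $X^{O(1)}$. So, unless $\#\cS_I\ll1$, there
is a point of $\cS_I$ for which $g(\lambda)$ is a $p$-adic unit. At that point
\[
r_1(\tau)(n-\alpha)=(\tau-\lambda)^eg(\tau).
\]
The left side is divisible by $p^k$. The right side has valuation exactly $e$,
because $m=1$. Hence $e\ge k$. Coprimality now gives $r_1(\lambda)\ne0$, and so
$\nu(G)\le k$.

Thus $R$ maps the $d$ conjugates of $\lambda$ to the $d$ roots of $f$, each with
ramification index at least $k$. It is also totally ramified at its pole. The
Riemann--Hurwitz formula gives
\[
2b-2\ge d(k-1)+(b-1),
\]
so $b\ge d(k-1)+1$. If equality holds, a rational M\"obius substitution moving
the pole to infinity turns $R$ into a special polynomial. Then $n\in\cE$, which
was excluded.
\end{proof}

\begin{proof}[Proof of \eqref{goal} when $|I|<1$ and $d\ge3$]
Write $\xi_+=\max(\xi,0)$. Since $T=9/(4\gamma w)$ and $w(4-w)\le4$,
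\[
E(t)_+=\frac{\gamma\,w(4-w)}9\,(T-t)_+\le\frac{4\gamma}9\,(T-t)_+.
\]
So \eqref{dim} and \eqref{CS} give
\[
\beta\le\frac{4\kappa}\gamma\,E(t)_++O(1/l)
\le\frac{16\kappa}9\,(T-t)_++O(1/l).
\]
By Proposition \ref{curve} with $l$ large, it suffices to check that
$\frac{16}9\kappa(T-t)_+\le(t_*-t)_+$.

If $m=2$, this holds because $\kappa\le1$ and $T=t_*/2$. If $m=1$, then
$T=t_*$, and we need $\kappa\le9/16$. This is clear for $a\ge2$. For $a=1$,
Lemma \ref{graph} lets us assume $b\ge d(k-1)+2\ge3k-1$, and then
\[
\kappa\le\frac{4k}{db}\le\frac{4k}{3(3k-1)}\le\frac8{15}<\frac9{16}.\qedhere
\]
\end{proof}

As $\eta$ is arbitrary, Lemma \ref{rigid}, \eqref{sum} and \eqref{goal} prove
Proposition \ref{large}, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{quad} and Corollary \ref{cor}}

\subsection{Proof of Theorem \ref{quad}}
Now $d=2$, so $m=1$ and $\gamma=2k$. We may assume $1/(2k-1)<\theta<1/2$. In
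place of the earlier definitions, put
\[
T=t_*=\frac{1+\theta}{2k},\qquad E(t)=\frac{2k}3\,(T-t).
\]
Then $t_*<\theta$, and $2k(T+2\eta)\le w$ for small $\eta$. Two things must be
checked: that Lemma \ref{det} holds with this $E$, and that
$\beta\le(T-t)_++O(1/l)$ for the curves not disposed of by Lemma \ref{graph}.
The rest of section \ref{proof} then applies unchanged. It gives
$N'''\ll X^\epsilon(X^{t_*}+H^{1/2})$, and the theorem follows.

\smallskip
\emph{The dimension.}
The space $V_l$ is now defined for every $l\ge0$. Its complexification is cut
out by conditions at the two conjugates of $(\alpha,\lambda)$. Move these
points to $(0,0)$ and $(\infty,\infty)$ by M\"obius substitutions in $x$ and
$y$. The space becomes the span of the monomials $x^iy^j$ with $0\le i\le l$
and $kl\le ki+j\le2kl$. Hence
\begin{equation}\label{dim2}
M=\dim V_l=(l+1)(kl+1).
\end{equation}

\emph{The determinant.}
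For $g\in\R[y]$ of degree at most $2k$, let $Ag\in\R[y]$ be the polynomial of
degree less than $2k$ such that $(y-\lambda)^k$ divides $\alpha g+Ag$, for both
conjugates of $(\alpha,\lambda)$. Then $xg+Ag\in V_1\otimes\R$.

Fix $\tau_0\in I$. For $0\le j\le2k$, let $g_j$ solve
$g_j+X^{-1}Ag_j=(y-\tau_0)^j$. Its coefficients are bounded. The polynomials
\begin{align*}
e_j&=xg_j+Ag_j=x(y-\tau_0)^j+(1-x/X)Ag_j,\\
\psi&=(1-x/X)\,\varphi(y)^k
\end{align*}
lie in $V_1\otimes\R$. Since $2kt\le w$, they satisfy
\[
|e_j|_I\ll X^{1-tj},\qquad|\psi|_I\ll X^{1-w}.
\]

For each $0\le i\le l$ and $0\le j\le2k(l-i)$, choose one product
\[
\psi^ie_{j_1}\cdots e_{j_{l-i}}\qquad\text{with}\qquad j_1+\dots+j_{l-i}=j.
\]
This gives exactly $M$ elements of $V_l\otimes\R$, depending continuously on
$(1/X,\tau_0)$. At $1/X=0$ their leading terms in $x$ are
$x^{l-i}\varphi^{ki}(y-\tau_0)^j$, so they are linearly independent. By
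compactness, for large $X$ they form a basis whose determinant, relative to a
fixed basis, is $\asymp1$.

The product indexed by $(i,j)$ has norm $\ll X^{l-wi-tj}$. The averages of $i$
and $j$ are $l/3+O(1)$ and $2kl/3+O(1)$. As $1-w/3-2kt/3=E(t)$, this proves
Lemma \ref{det} with the new $E$.

\smallskip
\emph{The curves.}
By \eqref{dim2}, the required bound for $\beta$ follows from
\begin{equation}\label{blocks}
\sum_sM_s^2\ge\tfrac43k^2l^3-O(l^2).
\end{equation}
For $a\ge2$ this is implied by \eqref{CS}. For $a=1$, Lemma \ref{graph} lets us
assume $b\ge2k$ and $\nu(G)\le k$. Division by $G^s$ then embeds $V^{(s)}$ in
$V_{l-s}$. Consequently
\[
\sum_{s=0}^l(l-s)M_s=lM-\sum_{s=1}^l\dim V^{(s)}\ge\tfrac23kl^3-O(l^2).
\]
Since $\sum_{s=0}^l(l-s)^2=l^3/3+O(l^2)$, Cauchy--Schwarz gives
\eqref{blocks}. \qed

\subsection{Proof of Corollary \ref{cor}}
The estimates \eqref{split} and \eqref{easy} hold for any $f$ without repeated
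roots. For large $p$, if $p^2\mid f(n)$ then $p^2\mid g(n)$ for one irreducible
factor $g$ of $f$. So it suffices to show $N'''\ll HX^{-\delta}$ for each
factor. For quadratic and cubic factors this was proved above, after cutting
the interval into shorter ones if necessary.

Let $g$ be linear. The primes $H^{1/2}<p\le X^{1/3}$ contribute $O(X^{1/3})$.
For larger $p$ we have $|g(n)|=cp^2$ with $c\ll X^{1/3}$, and each $c$ allows
$O(1+H/\sqrt{cX})$ values of $p$. The total is $O(X^{1/3}+HX^{-1/3})$. \qed

\appendix
\section{Sums of a power and a square-free integer}

Question 2 of \cite{Carmon} asks for the number of representations
$N=x^k+r$ with $r$ square-free. Granville's theorem does not apply, because the
polynomial $N-x^k$ varies with $N$. Nevertheless $ABC$ gives an answer. The
averaging over small prime factors used below is the device of Daboussi and
K\'atai \cite{Katai}.

\begin{thm}
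Assume the $ABC$ conjecture, and fix $k\ge2$. Let $c_N$ be the constant
$c_{f,2}$ for $f(x)=N-x^k$. Then, as $N\to\infty$,
\[
\#\{1\le x<N^{1/k}:N-x^k\text{ is square-free}\}=(c_N+o(1))N^{1/k}.
\]
\end{thm}

Here $c_N\asymp\prod_{p^2\mid N}(1-1/p)$. So this is an asymptotic formula
whenever that product stays bounded below, for instance for square-free $N$. It
does not produce representations when the product tends to zero.

\begin{proof}
Put $X=N^{1/k}$ and fix $Y>k$. If $p^2\mid N$, then $p^2\mid N-x^k$ exactly
when $p\mid x$. If $p\,\|\,N$, this never happens. If $p\nmid kN$, it happens in
at most $k$ classes modulo $p^2$.

Sieve exactly by the primes $p\le Y$ and the primes with $p^2\mid N$. This
leaves $(c_N+O(1/Y))X+O_Y(2^{\omega(N)})$ integers. The other primes up to $X$
remove $O(X/Y+X/\log X)$ of them. It remains to show that the set $\mathcal B$
of $x<X$ with $p^2\mid N-x^k$ for some $p>X$ has size $o(X)$.

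Fix $Z$. We claim that, for large $N$, each positive integer $y$ has
$\ell y\in\mathcal B$ for at most $2k$ primes $\ell\le Z$. Otherwise take
$r=2k+1$ such primes $\ell_j$, and put
\[
g=\gcd(N,y^k),\qquad u=N/g,\qquad v=y^k/g,\qquad
F(u,v)=\prod_{j=1}^r(u-\ell_j^kv).
\]
No prime $p>X$ divides $g$. So each factor $u-\ell_j^kv$ lies in $(0,u)$ and is
divisible by the square of a prime exceeding $X$. The radical of $F(u,v)$ is
therefore at most $(u/X)^r$.

On the other hand, $F$ is one of finitely many binary forms without repeated
factors. Under $ABC$, the radical of its value at coprime $u>v>0$ is
$\gg u^{r-2-\epsilon}$ \cite[Theorem 5]{Granville}. Hence
$X^{2k+1}\ll u^{2+\epsilon}\le X^{2k+k\epsilon}$, which is false for
$\epsilon<1/k$ and large $N$. This proves the claim.

Let $\omega_Z(x)$ count the primes $\ell\le Z$ dividing $x$, and let
$L=\sum_{\ell\le Z}1/\ell$. The claim gives
$\sum_{x\in\mathcal B}\omega_Z(x)\le2kX$. Tur\'an's inequality
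$\sum_{x\le X}(\omega_Z(x)-L)^2\ll XL$ and Cauchy--Schwarz then give
$\#\mathcal B\ll X/\sqrt L$ for large $N$. Since $Y$ and $Z$ are arbitrary, the
theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on
arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{BS} E. Bombieri and W. M. Schmidt, \emph{On Thue's equation}, Invent.
Math. \textbf{88} (1987), 69--81.

\bibitem{Browning} T. D. Browning, \emph{Power-free values of polynomials},
Arch. Math. \textbf{96} (2011), 139--150.

\bibitem{Carmon} D. Carmon, \emph{On square-free values of large polynomials
over the rational function field}, with an appendix by A. Entin,
arXiv:1605.07765.

\bibitem{Estermann} T. Estermann, \emph{Einige S\"atze \"uber quadratfreie
Zahlen}, Math. Ann. \textbf{105} (1931), 653--662.

\bibitem{Filaseta} M. Filaseta, \emph{Short interval results for $k$-free
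values of irreducible polynomials}, Acta Arith. \textbf{64} (1993), 249--270.

\bibitem{FT} M. Filaseta and O. Trifonov, \emph{On gaps between squarefree
numbers II}, J. London Math. Soc. (2) \textbf{45} (1992), 215--221.

\bibitem{FT96} M. Filaseta and O. Trifonov, \emph{The distribution of
fractional parts with applications to gap results in number theory}, Proc.
London Math. Soc. (3) \textbf{73} (1996), 241--278.

\bibitem{Granville} A. Granville, \emph{$ABC$ allows us to count squarefrees},
Internat. Math. Res. Notices (1998), no. 19, 991--1009.

\bibitem{HB02} D. R. Heath-Brown, \emph{The density of rational points on
curves and surfaces}, Ann. of Math. (2) \textbf{155} (2002), 553--595.

\bibitem{HB09} D. R. Heath-Brown, \emph{Sums and differences of three $k$th
powers}, J. Number Theory \textbf{129} (2009), 1579--1594.

\bibitem{HB12} D. R. Heath-Brown, \emph{Square-free values of $n^2+1$}, Acta
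Arith. \textbf{155} (2012), 1--13.

\bibitem{HB13} D. R. Heath-Brown, \emph{Power-free values of polynomials},
Q. J. Math. \textbf{64} (2013), 177--188.

\bibitem{Hooley} C. Hooley, \emph{On the power free values of polynomials},
Mathematika \textbf{14} (1967), 21--26.

\bibitem{HN} M. N. Huxley and M. Nair, \emph{Power free values of polynomials
III}, Proc. London Math. Soc. (3) \textbf{41} (1980), 66--82.

\bibitem{Katai} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta
Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem{Nair} M. Nair, \emph{Power free values of polynomials II}, Proc.
London Math. Soc. (3) \textbf{38} (1979), 353--368.

\bibitem{OpenAI} OpenAI, \emph{Squarefree values of quartics and power-free
values of polynomials}, preprint, September 2026,
\texttt{github.com/openai/math}.

\bibitem{Pandey} M. Pandey, \emph{Squarefree numbers in short intervals},
arXiv:2401.13981; an explicit version is arXiv:2608.06682.

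\bibitem{Poonen} B. Poonen, \emph{Squarefree values of multivariable
polynomials}, Duke Math. J. \textbf{118} (2003), 353--373.

\bibitem{Reuss} T. Reuss, \emph{Power-free values of polynomials}, Bull.
London Math. Soc. \textbf{47} (2015), 270--284.

\bibitem{Ricci} G. Ricci, \emph{Ricerche aritmetiche sui polinomi}, Rend. Circ.
Mat. Palermo \textbf{57} (1933), 433--475.

\bibitem{Tolev} D. I. Tolev, \emph{On the distribution of $r$-tuples of
squarefree numbers in short intervals}, Int. J. Number Theory \textbf{2}
(2006), 225--234.

\end{thebibliography}

\end{document}
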